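\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\DeclareMathOperator{\ndeg}{ndeg}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\RE}{\mathbb{R}_{\mathrm{E}}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fv}{\mathfrak v}
\renewcommand{\preceq}{\preccurlyeq}
\renewcommand{\succeq}{\succcurlyeq}
\renewcommand{\geq}{\geqslant}
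\renewcommand{\leq}{\leqslant}
\renewcommand{\epsilon}{\varepsilon}

\title{Interpolation in Hardy fields and an o-minimal structure for Boshernitzan's field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\E$ be the intersection of all maximal Hardy fields.
We show that $\E$ is the Hardy field of an o-minimal expansion of the real field.
In particular, $\E$ is closed under compositional inversion, which answers a question going back to Boshernitzan.
A set is definable in this expansion exactly when no curve with coordinates in a Hardy field enters and leaves it at arbitrarily large times, and every maximal Hardy field is an elementary extension of the expansion.
The main step is an interpolation theorem: any countable Hardy field can be extended by a germ that passes through infinitely many points of a prescribed sequence.
\end{abstract}

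\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A germ at $+\infty$ of a real-valued function is \textbf{hardian} if it lies in a Hardy field, that is, in a field of germs closed under differentiation.
Two hardian germs need not lie in a common Hardy field.
For instance, every solution of $y''+y=\exp(x^2)$ is hardian, but the difference of two distinct solutions oscillates~\cite[Proposition~3.7]{Bos86}.
Boshernitzan~\cite{Bos81,Bos82} singled out the germs that can be adjoined to \emph{every} Hardy field.
They form a Hardy field $\E$, the intersection of all maximal Hardy fields, which he proposed as a natural enlargement of Hardy's class of logarithmico-exponential functions.

The field $\E$ is real closed, is closed under exponentials, logarithms, integration, and composition, and consists of differentially algebraic germs~\cite{Bos81,Bos82}.
Boshernitzan conjectured that it is also the intersection of all maximal analytic Hardy fields.
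This was proved by Aschenbrenner, van den Dries, and van der Hoeven~\cite{ADH25}, using their determination of the first-order theory of maximal Hardy fields~\cite{ADH24}.

One closure property is missing from this list.
If $f\in\E$ tends to $+\infty$, does its compositional inverse belong to $\E$?
The question goes back to Boshernitzan's work and, to our knowledge, has remained open.
The inverse of $f$ is hardian, but there is no evident reason why it should be compatible with a given Hardy field.
For Hardy's own class the answer is negative, even up to asymptotic equivalence~\cite{DMM97}.
On the other hand, if $\cR$ is an o-minimal expansion of the real field, then the Hardy field $H(\cR)$ of germs of its definable unary functions is always closed under inversion.
We settle the question by showing that $\E$ has this form.

\begin{theoremA}[Theorem~\ref{thm:E} and Corollary~\ref{cor:inverse}]\label{thm:A}
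There is an o-minimal expansion $\RE$ of the real field with $H(\RE)=\E$.
In particular, the germs in $\E$ that tend to $+\infty$ form a group under composition.
\end{theoremA}

The structure $\RE$ has a direct description.
A \textbf{Hardy curve} in $\R^n$ is an $n$-tuple of germs from a single Hardy field.
We call a set $X\subseteq\R^n$ \textbf{non-oscillating} if, for each Hardy curve $\gamma$ in $\R^n$, either $\gamma(t)\in X$ for all large $t$ or $\gamma(t)\notin X$ for all large $t$.
We let $\RE$ be the expansion of the real field by all non-oscillating sets.

\begin{theoremA}[Theorems~\ref{thm:omin} and~\ref{thm:act}]\label{thm:B}
The structure $\RE$ is o-minimal, and its definable sets are exactly the non-oscillating sets.
Every maximal Hardy field is closed under the functions definable in $\RE$ and is thereby an elementary extension of $\RE$.
Every expansion of the real field with this closure property is a reduct of $\RE$, in the sense of definability.
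\end{theoremA}

The closest earlier o-minimality results are those of Wilkie~\cite{Wil96,Wil99} and Speissegger~\cite{Spe99} on the exponential, Pfaffian functions, and Rolle leaves, all of which come from first-order equations.
The structure $\RE$ defines its own Rolle leaves (Corollary~\ref{cor:rolle}), so it contains the Pfaffian closure of the real field, and our proof does not use those results.
Theorem~\ref{thm:A} places no bound on the order of the differential equations involved.
In higher order, non-oscillation of a solution does not by itself give o-minimality: Rolin, Sanz, and Sch\"afke~\cite{RSS07} found a non-oscillating trajectory of an analytic vector field that is definable in no o-minimal structure.

The non-oscillating sets are clearly closed under complements.
The difficulty is to project them, and for this we prove the following.

\begin{theoremA}[Theorem~\ref{thm:interpolation}]\label{thm:C}
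Let $H$ be a countable Hardy field, and let $(t_k)$ and $(y_k)$ be real sequences with $t_k\to+\infty$.
Then there is a germ $y$ in a Hardy field extension of $H$ such that $y(t_k)=y_k$ for infinitely many $k$.
\end{theoremA}

Our proof has parallels with the method by which Kaplan~\cite{Kap24} adds the power map $(f,r)\mapsto f^r$ to the theory of maximal Hardy fields.
Two ideas in that method have counterparts here.
The first is that a function singled out by a differential equation and an asymptotic normalization, as a power of an element close to $1$ is in~\cite[Lemma~2.3]{Kap24}, can be controlled through theorems about the bare differential field.
We argue similarly to show that the germs in $\E$ are definable.
The second is to go through the simple extensions classified in~\cite{ADH17} and to describe the non-immediate ones by monomials with independent logarithmic derivatives, on which new data can be chosen freely~\cite[Propositions~3.4 and~5.1]{Kap24}.
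Kaplan uses this freedom to extend embeddings.
We use similar monomials as coordinates on actual functions, in order to steer a function through a given point.

Theorem~\ref{thm:C} owes much to Sj\"odin~\cite{Sjo70} and to the theorem of Aschenbrenner, van den Dries, and van der Hoeven that countable gaps in Hardy fields can be filled~\cite{ADH23}.
Gluing successive approximations, and building a germ by prescribing an iterated logarithmic derivative and integrating back, are techniques from those papers.
Filling a gap only imposes eventual inequalities on the new germ, however, and projection requires exact values.
What we add is a continuous parameter at each stage of the construction, together with estimates that are uniform in this parameter.

\subsection*{Outline}
Section~\ref{sec:prelim} contains the facts that we quote and divides the cuts of a maximal Hardy field into those of finite and those of infinite depth.
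We prove Theorem~\ref{thm:C} for these two kinds of cuts in Sections~\ref{sec:finite} and~\ref{sec:infinite}.
In Section~\ref{sec:omin}, we deduce Theorems~\ref{thm:A} and~\ref{thm:B}.

\section{Preliminaries}\label{sec:prelim}

Our notation follows~\cite{ADH17}.
We use the same letter for a germ and for a representative of it, and $x$ is the germ of the identity.
When finitely many germs are under discussion, ``large $t$'' is always large enough that their representatives are as smooth as required and that the finitely many relations in use between them hold pointwise.

\subsection{Hardy fields}
Let $\cC^{<\infty}$ be the differential ring of germs that have a $\cC^r$ representative for each $r\in\N$.
A \textbf{Hardy field} is a differential subfield $H$ of $\cC^{<\infty}$, and a germ is \textbf{$H$-hardian} if it lies in a Hardy field containing $H$.
We write $H^>$ for the set of positive elements of $H$ and $H^{>\R}$ for the set of those tending to $+\infty$.
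We write $f\preceq g$ for $f=O(g)$, $f\prec g$ for $f=o(g)$, $f\asymp g$ for $f\preceq g\preceq f$, and $f^\dagger$ for $f'/f$.
By l'H\^opital's rule, $\log g\prec\log h$ implies $g^\dagger\prec h^\dagger$ for $g,h\in H^{>\R}$.

Throughout, $M$ denotes a maximal Hardy field, $M\{Y\}$ its ring of differential polynomials, and $\T$ the differential field of logarithmic-exponential transseries.

\begin{fact}[\cite{Bou76,Ros83}]\label{fact:liouville}
The field $M$ contains $\R(x)$, is real closed, and is closed under exponentials, logarithms of positive elements, and antiderivatives.
\end{fact}

\begin{fact}[{\cite[Theorem~11.19 and Corollary~6]{ADH24}}]\label{fact:ADH}
The $H$-field $M$ is $\omega$-free and newtonian.
As ordered valued differential fields, $M$ and $\T$ satisfy the same sentences with parameters from $\R(x)$.
\end{fact}

\begin{fact}[{\cite[Theorem~14.3 and (20.1)]{Bos82}}]\label{fact:dalg}
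Every element of $\E$ is differentially algebraic over $\R$.
\end{fact}

The next lemma is Boshernitzan's argument for the closure of $\E$ under composition.

\begin{lemma}\label{lem:compose}
If $f\in\E$ and $h\in M^{>\R}$, then $f\circ h\in M$.
\end{lemma}
\begin{proof}
Let $g$ be the compositional inverse of $h$.
For $a\in M$ we have $(a\circ g)'=(a'/h')\circ g$, so $M\circ g$ is a Hardy field containing $g$.
Extend it to a maximal Hardy field $N$.
In the same way, $N\circ h$ is a Hardy field.
It contains $M$, so it equals $M$, and $f\in N$.
\end{proof}

\begin{lemma}\label{lem:dagger}
If $g,h\in M^{>\R}$, then $g^{-p}\prec h^\dagger/g^\dagger\prec h^p$ for every real $p>0$.
\end{lemma}
\begin{proof}
The germ $h^{-p}h^\dagger$ is integrable at $+\infty$ and $g^\dagger$ is not, so $h^{-p}h^\dagger\prec g^\dagger$.
Now exchange $g$ and $h$.
\end{proof}

\subsection{Cuts and their depth}\label{subsec:cuts}
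A \textbf{cut} $\xi$ of $M$ is a partition of $M$ into a downward closed lower part and an upper part, either of which may be empty.
We write $h<\xi$ or $h>\xi$ according to the part that contains $h$.
The cut with empty upper part is denoted by $+\infty$.
Monotone bijections of $M$ act on cuts, so that $c\pm\xi$ is defined for $c\in M$.

A \textbf{scale} is a cut $\mu$ such that $0<\mu$ and such that $h<\mu$ implies $2h<\mu$.
A scale is determined by the partition it induces on $M^>$, and both parts of this partition are unions of $\asymp$-classes.
Hence $\mu^{-1}$ and $\fm\mu$, for $\fm\in M^>$, are defined and are again scales.
The map $h\mapsto h^\dagger\colon M^>\to M$ is surjective, and if $0<g<\mu<h$, then $h/g\succ1$, so $g^\dagger<h^\dagger$.
There is therefore a unique cut $\mu^\dagger$ such that
\begin{equation}\label{eq:mudagger}
h<\mu\ \Longleftrightarrow\ h^\dagger<\mu^\dagger\qquad(h\in M^>).
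\end{equation}

We call a cut \textbf{centered} if it has the form $c+\eta\mu$ with $c\in M$, $\eta\in\{\pm1\}$, and $\mu$ a scale.
Given a cut $\xi$, put $\xi_0\coloneqq\xi$, and as long as $\xi_n$ is centered, choose a presentation and continue as follows:
\begin{equation}\label{eq:tower}
\xi_n=c_n+\eta_n\mu_n,\qquad \xi_{n+1}\coloneqq\mu_n^\dagger.
\end{equation}
With these choices fixed, we say that $\xi$ has \textbf{finite depth} if we reach a cut $\xi_m$ that is not centered, and \textbf{infinite depth} otherwise.

\subsection{Cuts that are not centered}
For nonzero $P\in M\{Y\}$, $a\in M$, and $\fm\in M^\times$, put $P_{+a,\times\fm}\coloneqq P(a+\fm Y)$.
We only need the Newton degree of~\cite[Chapter~11]{ADH17} when it is zero.
If $\ndeg P_{+a,\times\fm}=0$, then $P(a)\neq0$ and there is $\tau\in M^{>\R}$ such that, with $\delta\coloneqq d/d\tau$,
\begin{equation}\label{eq:ndeg}
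P(a+\fm Z)=P(a)\big(1+R(Z,\delta Z,\ldots,\delta^rZ)\big),
\end{equation}
where $r$ is the order of $P$ and $R$ is a polynomial over $M$ with all coefficients $\prec1$.
Here $\tau$ is an antiderivative of a positive active $\phi$ for which the compositional conjugate of $P_{+a,\times\fm}$ by $\phi$ has dominant degree $0$.

\begin{fact}\label{fact:Z}
Let $\ell\notin M$ lie in an elementary extension of the ordered valued differential field $M$, and suppose that for each $a\in M$ there is $b\in M$ with $\ell-b\prec\ell-a$.
Then for each nonzero $P\in M\{Y\}$ there are $a\in M$ and $\fv\in M^\times$ such that $\ell-a\prec\fv$ and $\ndeg P_{+a,\times\fm}=0$ for all $\fm\in M^\times$ with $\fm\prec\fv$.
\end{fact}

In the notation of~\cite[Section~11.4]{ADH17}, this says that $Z(M,\ell)=\emptyset$.
If that set were nonempty, then~\cite[Lemma~11.4.8]{ADH17} would give a proper immediate differentially algebraic asymptotic extension of $M$.
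By~\cite[Theorem~14.0.2]{ADH17}, an $\omega$-free newtonian $H$-field with divisible value group has no such extension.

\begin{lemma}\label{lem:ball}
Let $\xi$ be a cut that is not centered, and let $P\in M\{Y\}$ be nonzero.
Then there are $a\in M$, $\fm\in M^>$, and $\tau\in M^{>\R}$ such that $a-\fm<\xi<a+\fm$, $P(a)\neq0$, and~\eqref{eq:ndeg} holds.
\end{lemma}
\begin{proof}
Let $\ell$ realize $\xi$ in an elementary extension of $M$, and let $a\in M$.
As neither $\xi-a$ nor $a-\xi$ is a scale, there is $g\in M^>$ with $g<|\ell-a|<2g$.
Put $\alpha\coloneqq\sup\{p\in\R:a+pg<\xi\}$ and $b\coloneqq a+\alpha g$, so that $|\ell-b|<pg$ for all real $p>0$.
There is also $g_1\in M^>$ with $g_1<|\ell-b|<2g_1$.
Then $\ell-b\asymp g_1\prec g\asymp\ell-a$.

Thus Fact~\ref{fact:Z} applies, and we take $a$ and $\fv$ as given there.
Since $\ell-a$ is asymptotic to an element of the real closed field $M$, there is $\fm\in M^>$ with $\ell-a\prec\fm\prec\fv$.
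\end{proof}

\section{Interpolation at cuts of finite depth}\label{sec:finite}

In this section and the next, $H$ is a countable Hardy subfield of $M$, $(t_k)$ is a real sequence tending to $+\infty$, and $\cU$ is a nonprincipal ultrafilter on $\N$.
``Almost all $k$'' refers to $\cU$.
A real sequence $(y_k)$ \textbf{realizes} a cut $\xi$ if for each $h\in M$ we have, for almost all $k$,
\[
h(t_k)<y_k\ \text{ if }h<\xi,\qquad h(t_k)>y_k\ \text{ if }h>\xi.
\]
We say that $(y_k)$ is \textbf{interpolated over $H$} if some $H$-hardian germ $y$ satisfies $y(t_k)=y_k$ for infinitely many $k$.
In proving this, we are free to enlarge $H$ by finitely many elements of $M$.
We also fix a smooth function $\chi\colon\R\to[0,1]$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,+\infty)$.

\subsection{Limits of good functions}
Enumerate the nonzero elements of $H\{Y\}$ as $Q_1,Q_2,\ldots$, and fix continuous representatives on $\R$ of their coefficients.
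Choose integers $1\leq r_1<r_2<\cdots$ such that $Q_1,\ldots,Q_j$ have order at most $r_j$.
A function $f$ is \textbf{$j$-good} on an open interval if it is $\cC^{r_j}$ there and none of $Q_1(f),\ldots,Q_j(f)$ has a zero there.

\begin{lemma}\label{lem:limit}
Let $f_0,f_1,\ldots$ be functions on $[0,+\infty)$ and let $0<s_1<s_2<\cdots$ tend to $+\infty$.
Suppose that for each $j\geq1$, the function $f_j$ agrees with $f_{j-1}$ on $[0,s_j+1]$ and is $j$-good on $(s_j,+\infty)$.
Then the germ of $f\coloneqq\lim_jf_j$ is $H$-hardian.
\end{lemma}
\begin{proof}
The function $f$ agrees with $f_i$ on $[0,s_{i+1}+1]$, so it is $i$-good on $(s_i,s_{i+1}+1)$.
For $i\geq j$ these intervals cover $(s_j,+\infty)$, so $f$ is $j$-good there.
Hence $f\in\cC^{<\infty}$, and $Q(f)$ is a unit of $\cC^{<\infty}$ for each nonzero $Q\in H\{Y\}$.
The fraction field of $H\{f\}$ is therefore a Hardy field.
\end{proof}

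In both applications of this lemma, each $f_j$ has its germ in $M$.
At stage $j$ we reach one of the prescribed points, and we then return to an element of $M$ that is close enough to the cut to begin stage $j+1$.

\subsection{The construction}

\begin{proposition}\label{prop:finite}
If $(y_k)$ realizes a cut of finite depth, then it is interpolated over $H$.
\end{proposition}
\begin{proof}
Let $\xi=\xi_0,\ldots,\xi_m$ be as in~\eqref{eq:tower}, with $\xi_m$ not centered.
Arrange that $c_0,\ldots,c_{m-1}\in H$, and choose continuous representatives of these germs on $[0,+\infty)$.
For continuous $f\colon[0,+\infty)\to\R$, put
\[
(\Theta_nf)(t)\coloneqq c_n(t)+\eta_n\exp\int_0^tf,\qquad \Theta\coloneqq\Theta_0\circ\cdots\circ\Theta_{m-1},
\]
with $\Theta$ the identity if $m=0$.
The value $(\Theta f)(t)$ depends only on $f|_{[0,t]}$, and it does so continuously for the supremum norm.
If $f$ is $H$-hardian, then so is $\Theta f$, by Fact~\ref{fact:liouville}.
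If the germs of $f$ and $g$ lie in $M$ on opposite sides of $\xi_m$, then by~\eqref{eq:mudagger} the germs of $\Theta f$ and $\Theta g$ lie in $M$ on opposite sides of $\xi$.

For each $j\geq1$, apply Lemma~\ref{lem:ball} to $\xi_m$ and $Q_1\cdots Q_j$ to get $a_j,\fm_j,\tau_j$.
Let $I_j$ be the interval $[a_j-\fm_j,a_j+\fm_j]$ of $M$.
Each $I_j$ has its endpoints on opposite sides of $\xi_m$, so we can choose $b_0\in I_1$ and $b_j\in I_j\cap I_{j+1}$ for $j\geq1$.
We construct continuous functions $f_j$ with germ $b_j$, numbers $s_j$ as in Lemma~\ref{lem:limit}, and indices $k_j$ such that
\[
s_j<t_{k_j}<s_{j+1},\qquad(\Theta f_j)(t_{k_j})=y_{k_j}.
\]
This suffices: the limit $f$ is $H$-hardian, and $\Theta f$ takes the value $y_{k_j}$ at $t_{k_j}$ for each $j$.

Let $f_0$ be any continuous representative of $b_0$, and suppose that $f_{j-1}$ has been constructed.
Write $a,\fm,\tau,r$ for $a_j,\fm_j,\tau_j,r_j$, and put
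\[
\delta\coloneqq d/d\tau,\qquad z\coloneqq(f_{j-1}-a)/\fm,\qquad z^*\coloneqq(b_j-a)/\fm.
\]
The derivative of a bounded element of $M$ is integrable, while $\tau'$ is not, so $\delta$ maps bounded elements of $M$ to bounded elements.
Hence all $\delta^iz$ and $\delta^iz^*$ are bounded.
For large $s$ put $\chi_s\coloneqq\chi(\tau-\tau(s))$, and for $t>s$ and $\theta\in[-1,1]$ put
\[
z_\theta\coloneqq(1-\chi_s)z+\chi_s\theta,\qquad z_{\theta,t}\coloneqq(1-\chi_t)z_\theta+\chi_tz^*.
\]
By the Leibniz rule, on a fixed half-line the functions $\delta^iz_{\theta,t}$ with $i\leq r$ are bounded by a constant independent of $s$, $t$, and $\theta$.
As the coefficients of $R$ in~\eqref{eq:ndeg} tend to $0$, there is $s_j$ such that all the functions $a+\fm z_{\theta,t}$ with $s>s_j$ are $j$-good on $(s_j,+\infty)$.
Take such an $s_j>j$, larger than $t_{k_{j-1}}$ if $j>1$, and fix $s\coloneqq s_j+1$.

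Let $F_\theta$ equal $f_{j-1}$ on $[0,s]$ and $a+\fm z_\theta$ on $[s,+\infty)$.
The germs of $F_{-1}$ and $F_1$ are $a-\fm$ and $a+\fm$, so those of $\Theta F_{-1}$ and $\Theta F_1$ lie on opposite sides of $\xi$.
Choose $k=k_j$ with $t_k>s$ such that $y_k$ lies between $(\Theta F_{-1})(t_k)$ and $(\Theta F_1)(t_k)$.
The intermediate value theorem gives $\theta$ with $(\Theta F_\theta)(t_k)=y_k$.
Let $f_j$ equal $f_{j-1}$ on $[0,s]$ and $a+\fm z_{\theta,t_k}$ on $[s,+\infty)$.
Then $f_j$ agrees with $F_\theta$ on $[0,t_k]$, has germ $b_j$, and is $j$-good on $(s_j,+\infty)$.
\end{proof}

\section{Interpolation at cuts of infinite depth}\label{sec:infinite}

In this section, $\xi$ is a cut of infinite depth.
We first introduce monomial coordinates near $\xi$.
We then find regions in these coordinates on which a given differential polynomial has no zero, and we show how to move within such a region.

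\subsection{Coordinates}
With notation as in~\eqref{eq:tower}, choose $\fm_n\in M^>$ with $\fm_n^\dagger=c_{n+1}$, and put
\[
\nu_n\coloneqq(\mu_n/\fm_n)^{\eta_{n+1}},\qquad\phi_n\coloneqq\fm_{n+1},\qquad\sigma_n\coloneqq\eta_{n+2}.
\]
Each $\nu_n$ is a scale, and
\begin{equation}\label{eq:xi}
\xi=c_0+\eta_0\fm_0\nu_0^{\eta_1}.
\end{equation}
Since $\mu_n^\dagger=c_{n+1}+\eta_{n+1}\mu_{n+1}$ and $\mu_{n+1}=\phi_n\nu_{n+1}^{\sigma_n}$, we obtain from~\eqref{eq:mudagger} that
\begin{equation}\label{eq:nu}
h<\nu_n\ \Longleftrightarrow\ h^\dagger<\phi_n\nu_{n+1}^{\sigma_n}\qquad(h\in M^>).
\end{equation}
If $\nu_0=+\infty$, then~\eqref{eq:nu} also holds with $\nu_n=+\infty$, $\phi_n=1$, and $\sigma_n=1$ for all $n$.
We make this choice and call it the \textbf{unbounded case}.

The cut on the right of~\eqref{eq:nu} is a scale.
It follows that $1<\nu_n$ and that $\nu_n$ is \textbf{power invariant}: for real $p>0$, the elements $h$ and $h^p$ of $M^>$ lie on the same side of $\nu_n$.
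The same then holds for $\nu_n^{-1}$.

For a positive germ or function $h$ with $h^\dagger>0$, put
\[
D_nh\coloneqq(h^\dagger/\phi_n)^{\sigma_n}.
\]
Set $h_{[0]}\coloneqq h$ and $h_{[n+1]}\coloneqq D_nh_{[n]}$, as long as this is defined.
By~\eqref{eq:nu}, two elements of $M$ in the domain of $D_n$ lie on opposite sides of $\nu_n$ if and only if their images lie on opposite sides of $\nu_{n+1}$.

\begin{lemma}\label{lem:flat}
For each $n$ there is $\lambda_n\in M^{>\R}$ with $\lambda_n<\nu_n$ such that $\log D_nh\prec\log h$ for all $h\in M$ with $h\geq\lambda_n$.
\end{lemma}
\begin{proof}
Write $\phi_n=\Phi^\rho\Phi^\dagger$ with $\Phi\in M^{>\R}$ and $\rho\in\{\pm1\}$.
To do so, take $\Phi'=\phi_n$ and $\rho=1$ if $\phi_n$ is not integrable, and otherwise take $\Phi(t)=1/\int_t^\infty\phi_n$ and $\rho=-1$.
The germ $\exp(-2\Phi^{-1/2})$ is less than $1$ and has logarithmic derivative $\phi_n\Phi^{-\rho-1/2}$, so $\Phi^{-\rho-1/2}<\nu_{n+1}^{\sigma_n}$ by~\eqref{eq:nu}.
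The exponents $-\rho\pm1/2$ have the same sign, so power invariance gives $\Phi^{-\rho+1/2}<\nu_{n+1}^{\sigma_n}$.
Put $\lambda_n\coloneqq\exp(2\Phi^{1/2})$.
Then $\lambda_n^\dagger=\phi_n\Phi^{-\rho+1/2}$, so $\lambda_n<\nu_n$.

If $h\geq\lambda_n$, then $\log\Phi\prec\log h$.
As $h^\dagger/\phi_n=\Phi^{-\rho}h^\dagger/\Phi^\dagger$, Lemma~\ref{lem:dagger} gives $\log(h^\dagger/\phi_n)\prec\log h$.
\end{proof}

Outside the unbounded case, every $\nu_n$ has a nonempty upper part: if $w>\nu_n$, then one of $D_n\lambda_n$ and $D_nw$ lies above $\nu_{n+1}$.
A \textbf{neighborhood of $\nu_n$} is a subset of $M$ containing an interval $[u,w]$ with $\lambda_n\leq u<\nu_n<w$.
In the unbounded case we read $w$ as $\infty$, here and below, and omit all upper bounds involving it.

\begin{lemma}\label{lem:nbhd}\
\begin{enumerate}
\item For each neighborhood $V$ of $\nu_{n+1}$, there is a neighborhood $U$ of $\nu_n$ with $D_n(U)\subseteq V$.
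\item For each neighborhood $U$ of $\nu_n$, there is a neighborhood $V$ of $\nu_{n+1}$ with $D_n^{-1}(V)\subseteq U$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\mu\coloneqq\phi_n\nu_{n+1}^{\sigma_n}$.
Under the monotone bijection $g\mapsto\phi_ng^{\sigma_n}$ of $M^>$, neighborhoods of $\nu_{n+1}$ correspond to sets containing an interval $[g_0,g_1]$ with $0<g_0<\mu<g_1$.

For (1), we may assume that $g_0\geq\lambda_n^\dagger$, so $g_0$ is not integrable.
Take $u,w\in M^>$ with $u^\dagger=2g_0$ and $w^\dagger=g_1/2$.
Then $\lambda_n\leq u<\nu_n<w$.
For $h\in M^>$, the inequality $h^\dagger\leq g_0$ gives $h\prec u$, and $h^\dagger\geq g_1$ gives $h\succ w$.
So $h\in[u,w]$ implies $h^\dagger\in[g_0,g_1]$.

For (2), let $[u,w]\subseteq U$ be as in the definition, and put $g_0\coloneqq2u^\dagger$ and $g_1\coloneqq w^\dagger/2$.
Then $0<g_0<\mu<g_1$, and $h^\dagger\in[g_0,g_1]$ implies $u\prec h\prec w$ for $h\in M^>$.
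\end{proof}

\subsection{Tubes}
Let $r\geq1$.
A \textbf{tube of order $r$} is given by a real number $\epsilon\in(0,1)$ and elements $u<\nu_0<w$ of $M$ such that $u_{[n]}$ and $w_{[n]}$ are defined and at least $\lambda_n$ for all $n\leq r$.
These two elements lie on opposite sides of $\nu_n$.
We let $u_n$ be the smaller and $w_n$ the larger.
In the unbounded case, $u_n=u_{[n]}$ and $w_n=\infty$.
A point $(g_0,\ldots,g_r)\in\R^{r+1}$ is \textbf{in the tube at time $t$} if
\begin{equation}\label{eq:tube}
u_n(t)\leq g_n\leq w_n(t)\quad(n\leq r),\qquad g_{n+1}\leq g_n^\epsilon\quad(n<r).
\end{equation}
A function $g$ is in the tube at time $t$ if $(g_{[0]}(t),\ldots,g_{[r]}(t))$ is.
Tubes have the following properties.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} For $n<r$ and large $t$, if $u_{n+1}(t)\leq g\leq w_{n+1}(t)$, then $u_n^\dagger(t)\leq\phi_n(t)g^{\sigma_n}\leq w_n^\dagger(t)$.
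\item\label{T2} For $n<r$, we have $u_{n+1}\leq u_n^\epsilon$.
\item\label{T3} The elements of $M$ that are eventually in the tube form a neighborhood of $\nu_0$ containing $u$.
\end{enumerate}
For~\ref{T1}, note that $g\mapsto\phi_ng^{\sigma_n}$ is monotone and takes $\{u_{n+1},w_{n+1}\}$ to $\{u_n^\dagger,w_n^\dagger\}$.
For~\ref{T2}, we have $u_{n+1}\leq D_nu_n\leq u_n^\epsilon$ by Lemma~\ref{lem:flat}.
Property~\ref{T3} follows from Lemmas~\ref{lem:flat} and~\ref{lem:nbhd}(1).

\begin{lemma}\label{lem:tube}
For each $j\geq1$, there is a tube of order $r=r_j$ such that the following hold for large $t$.
\begin{enumerate}[label=(\alph*)]
\item\label{tubea} If a $\cC^r$ function $g$ is in the tube at time $t$, then none of $Q_1(g),\ldots,Q_j(g)$ vanishes at $t$.
\item\label{tubeb} If $0\leq n\leq r-2$, $u_{n+1}(t)\leq g_{n+1}\leq w_{n+1}(t)$, and $1\leq g_{n+2}\leq g_{n+1}^\epsilon$, then
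\[
\phi_{n+1}(t)\,g_{n+2}^{\sigma_{n+1}}\leq\epsilon\,\phi_n(t)\,g_{n+1}^{\sigma_n}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Put $P\coloneqq Q_1\cdots Q_j$.
In the fraction field of $M\{Y\}$, put $G_0\coloneqq Y$ and $G_{n+1}\coloneqq(G_n^\dagger/\phi_n)^{\sigma_n}$.
Repeated use of $G_n'=\phi_nG_nG_{n+1}^{\sigma_n}$ expresses $P$ as a Laurent polynomial $\widetilde P$ in $G_0,\ldots,G_r$ over $M$, which is nonzero since $P$ is.
The same computation gives $P(g)=\widetilde P(g_{[0]},\ldots,g_{[r]})$ for functions $g$ in a tube of order $r$, on a half-line independent of $g$.

Consider the finite list consisting of the quotients of distinct terms of $\widetilde P$ and the terms
\begin{equation}\label{eq:extra}
(\phi_{n+1}/\phi_n)\,G_{n+1}^{-\sigma_n}G_{n+2}^{\sigma_{n+1}}\qquad(0\leq n\leq r-2).
\end{equation}
Let $d\geq1$ bound the absolute values of all exponents in the list, and put $\epsilon\coloneqq1/(2d+1)$, so that $d(\epsilon+\epsilon^2+\cdots)=1/2$.
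We choose the tube so that each term in the list tends in absolute value either to $0$ or to $\infty$ as $t\to+\infty$, uniformly on the tube.

After inverting it if necessary, such a term is $hG_n^{i_n}\cdots G_l^{i_l}$ with $h\in M^\times$, $n\leq l\leq r$, and $i_n>0$.
If $g_n,\ldots,g_l\geq1$ and $g_{m+1}\leq g_m^\epsilon$ for $n\leq m<l$, then
\[
g_n^{1/2}\leq g_n^{i_n}\cdots g_l^{i_l}\leq g_n^{d+1}.
\]
If $1/|h|<\nu_n$, we require that $u_n\geq\max(\lambda_n,1/|h|)^3$.
For $g_n\geq u_n$, the term then has absolute value at least $\lambda_n^{1/2}$, which tends to $\infty$.
If $1/|h|>\nu_n$, we require that $w_n\leq|h|^{-1/(2d+2)}$.
For $g_n\leq w_n$, the term then has absolute value at most $|h|^{1/2}$, which tends to $0$.
By power invariance, each requirement holds once $u_{[n]}$ and $w_{[n]}$ lie in a suitable neighborhood of $\nu_n$.
By Lemma~\ref{lem:nbhd}(1), we can choose $u$ and $w$ that meet all of them.

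Let $\widetilde P$ have $N$ terms.
For large $t$ and any point in the tube at time $t$, the absolute values of any two terms differ by a factor greater than $N$.
The largest term then outweighs the sum of the others, which proves~\ref{tubea}.

For~\eqref{eq:extra}, the estimates above use only the hypotheses in~\ref{tubeb}, so it remains to exclude the limit $\infty$.
Along $u$, which is eventually in the tube, this term equals $u_{[n+1]}^\dagger/u_{[n]}^\dagger$.
This tends to $0$ by Lemma~\ref{lem:flat} and l'H\^opital's rule.
\end{proof}

\subsection{Steering}
In this subsection, fix $j$ and a tube of order $r=r_j$ as in Lemma~\ref{lem:tube}.
Let $f$ be a function on $[0,+\infty)$ whose germ lies in $M$ and is eventually in the tube.
Take $s$ so large that on $(s-1,+\infty)$ the function $f$ is $\cC^r$ and in the tube, all $u_n\geq1$, and \ref{T1}, \ref{T2}, \ref{tubea}, and~\ref{tubeb} hold pointwise.

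A \textbf{control} is a continuous function $\kappa\colon[s,+\infty)\to\R$ with $u_r\leq\kappa\leq w_r$ and $\kappa(s)=f_{[r]}(s)$.
Given a control $\kappa$, consider on $[s,+\infty)$ the system
\begin{equation}\label{eq:system}
g_r=\max\big(u_r,\min(\kappa,g_{r-1}^\epsilon)\big),\qquad g_n'=\phi_ng_ng_{n+1}^{\sigma_n},\quad g_n(s)=f_{[n]}(s)\quad(n<r).
\end{equation}
The equation for $g_{r-1}$ is a scalar equation whose right side is continuous, and locally Lipschitz in $g_{r-1}>0$.
Since $u_r\leq g_r\leq\kappa$, the function $g_{r-1}^\dagger$ is bounded on bounded intervals.
So there is a unique positive solution on all of $[s,+\infty)$, and $g_{r-2},\ldots,g_0$ are obtained from it by integration.
Let $f_\kappa$ equal $f$ on $[0,s]$ and $g_0$ on $[s,+\infty)$.
For $t\geq s$, the value $f_\kappa(t)$ depends only on $\kappa|_{[s,t]}$, and it does so continuously for the supremum norm.

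\begin{lemma}\label{lem:steer}
Let $\kappa$ be a control.
\begin{enumerate}
\item The function $f_\kappa$ is in the tube and $j$-good on $(s-1,+\infty)$, and $g_r=\min(\kappa,g_{r-1}^\epsilon)$.
\item If the germ of $\kappa$ lies in $M$, then so does the germ of $f_\kappa$, and $(f_\kappa)_{[r]}=\kappa$ as germs.
\end{enumerate}
\end{lemma}
\begin{proof}
As $f$ is in the tube at time $s$, we have $g_r(s)=f_{[r]}(s)$.
Extend each $g_n$ by $f_{[n]}$ to the left of $s$.
The extended functions are continuous and satisfy $g_n'=\phi_ng_ng_{n+1}^{\sigma_n}$ for $n<r$.
Hence $g_n$ is $\cC^{r-n}$ on $(s-1,+\infty)$, and $(f_\kappa)_{[n]}=g_n$.

We now work on $[s,+\infty)$.
We have $u_r\leq g_r\leq w_r$.
If $u_{n+1}\leq g_{n+1}\leq w_{n+1}$, then $u_n^\dagger\leq g_n^\dagger\leq w_n^\dagger$ by~\ref{T1}, so the inequalities $u_n\leq g_n\leq w_n$ persist from time $s$ on.
By downward induction they hold for all $n$.
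Now~\ref{T2} gives $g_{r-1}^\epsilon\geq u_r$, so $g_r=\min(\kappa,g_{r-1}^\epsilon)$.
If $n\leq r-2$ and $g_{n+2}\leq g_{n+1}^\epsilon$, then~\ref{tubeb} gives $g_{n+1}^\dagger\leq\epsilon g_n^\dagger$, so the inequality $g_{n+1}\leq g_n^\epsilon$ also persists.
A second downward induction gives all of~\eqref{eq:tube}, and (1) follows from~\ref{tubea}.

For (2), write $g,\phi,\sigma$ for $g_{r-1},\phi_{r-1},\sigma_{r-1}$, and put $q\coloneqq\kappa^{1/\epsilon}\in M$.
We claim that $g\geq q$ eventually.
Suppose first that $g<q$ eventually.
Then $g^\dagger=\phi g^{\epsilon\sigma}$, so $(g^{-\epsilon\sigma})'=-\epsilon\sigma\phi$ and the germ of $g$ lies in $M$.
But $g\geq\lambda_{r-1}$ and $D_{r-1}g=g^\epsilon$, contradicting Lemma~\ref{lem:flat}.
So $g\geq q$ at arbitrarily large times.

Next, take $h\in M^>$ with $h^\dagger=\phi\kappa^\sigma$.
By~\ref{T1} we have $h^\dagger\geq u_{r-1}^\dagger$, so after multiplying $h$ by a constant we may assume that $h\geq u_{r-1}$.
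As $\kappa=D_{r-1}h$, Lemma~\ref{lem:flat} gives $\kappa^\dagger\prec h^\dagger$.
Thus, at every large time at which $g=q$, we have
\[
g^\dagger=\phi\kappa^\sigma=h^\dagger>\kappa^\dagger/\epsilon=q^\dagger.
\]
So $g/q$ cannot cross the value $1$ downward at large times, which proves the claim.
It follows that $g_r=\kappa$ eventually, and the germs of $g_{r-1},\ldots,g_0$ lie in $M$ by Fact~\ref{fact:liouville}.
\end{proof}

\begin{lemma}\label{lem:hit}
Suppose that $(y_k)$ realizes $\nu_0$, and let $U$ be a neighborhood of $\nu_0$.
Then there are a control $\kappa$ and an index $k$ with $t_k>s$ such that $f_\kappa(t_k)=y_k$ and the germ of $f_\kappa$ lies in $U$.
\end{lemma}
\begin{proof}
For $a\in\R$, put $\chi_a(t)\coloneqq\chi(t-a)$.
We first find a control $\kappa^*$ and an index $k$ with $t_k>s$ and $f_{\kappa^*}(t_k)=y_k$.

Outside the unbounded case, consider the controls
\[
\kappa_\theta\coloneqq(1-\chi_s)f_{[r]}+\chi_s\big((1-\theta)u_r+\theta w_r\big)\qquad(0\leq\theta\leq1).
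\]
The germs of $\kappa_0$ and $\kappa_1$ lie on opposite sides of $\nu_r$.
By Lemma~\ref{lem:steer}(2) and~\eqref{eq:nu}, the germs of $f_{\kappa_0}$ and $f_{\kappa_1}$ lie in $M$ on opposite sides of $\nu_0$.
Choose $k$ with $t_k>s$ such that $y_k$ lies between $f_{\kappa_0}(t_k)$ and $f_{\kappa_1}(t_k)$.
The intermediate value theorem gives $\kappa^*$ among the $\kappa_\theta$.

In the unbounded case, use instead
\[
\kappa_\theta\coloneqq(1-\chi_s)f_{[r]}+\chi_s(u_r+\theta)\qquad(\theta\geq0).
\]
The germ of $f_{\kappa_0}$ lies in $M$, so we can choose $k$ with $t_k>s+1+1/\epsilon$ and $f_{\kappa_0}(t_k)<y_k$.
We claim that $f_{\kappa_\theta}(t_k)>y_k$ for $\theta=y_k$.
If not, then since $g_0$ is increasing, we have $g_{r-1}^\epsilon\leq g_0\leq\theta\leq\kappa_\theta$ on $[s+1,t_k]$.
On this interval, then, $g_r=g_{r-1}^\epsilon$ and $(g_{r-1}^{-\epsilon})'=-\epsilon$.
This is impossible, because $0<g_{r-1}^{-\epsilon}\leq1$ and the interval is longer than $1/\epsilon$.
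Again the intermediate value theorem gives $\kappa^*$.

By $r$ applications of Lemma~\ref{lem:nbhd}(2), there is a neighborhood $V$ of $\nu_r$ such that every $h\in M^>$ with $h_{[r]}\in V$ lies in $U$.
Choose $b\in V\cap[u_r,w_r]$, with a continuous representative satisfying $u_r\leq b\leq w_r$ on $[s,+\infty)$, and put
\[
\kappa\coloneqq(1-\chi_{t_k})\kappa^*+\chi_{t_k}b.
\]
This control agrees with $\kappa^*$ on $[s,t_k]$, so $f_\kappa(t_k)=y_k$.
Its germ is $b$, so the germ of $f_\kappa$ lies in $U$ by Lemma~\ref{lem:steer}(2).
\end{proof}

\subsection{The interpolation theorem}

\begin{proposition}\label{prop:infinite}
If $(y_k)$ realizes a cut of infinite depth, then it is interpolated over $H$.
\end{proposition}
\begin{proof}
Arrange that $c_0,\fm_0\in H$.
After discarding a set of indices that is not in $\cU$, we see from~\eqref{eq:xi} that the numbers
\[
\big(\eta_0(y_k-c_0(t_k))/\fm_0(t_k)\big)^{\eta_1}
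\]
are positive and realize $\nu_0$.
If an $H$-hardian germ $g$ interpolates them, then $c_0+\eta_0\fm_0g^{\eta_1}$ is $H$-hardian and interpolates $(y_k)$.
So we may assume that $(y_k)$ realizes $\nu_0$.

For each $j\geq1$, take a tube as in Lemma~\ref{lem:tube}, and let $U_j$ be the neighborhood of $\nu_0$ given by~\ref{T3}.
Let $f_0$ represent an element of $U_1$.
Suppose that $f_{j-1}$ has been constructed with germ in $U_j$.
Choose $s_j>j$, larger than $t_{k_{j-1}}$ if $j>1$, and so large that the previous subsection applies to the $j$th tube with $f=f_{j-1}$ and $s=s_j+1$.
Lemmas~\ref{lem:steer} and~\ref{lem:hit} give a function $f_j$ and an index $k_j$ with the following properties: $f_j$ agrees with $f_{j-1}$ on $[0,s_j+1]$, it is $j$-good on $(s_j,+\infty)$, its germ lies in $U_{j+1}$, and $f_j(t_{k_j})=y_{k_j}$ with $t_{k_j}>s_j$.
The limit of the $f_j$ takes the value $y_{k_j}$ at $t_{k_j}$ for each $j$, and it is $H$-hardian by Lemma~\ref{lem:limit}.
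\end{proof}

\begin{theorem}\label{thm:interpolation}
Let $H$ be a countable Hardy field, and let $(t_k)$ and $(y_k)$ be real sequences with $t_k\to+\infty$.
Then some $H$-hardian germ $y$ satisfies $y(t_k)=y_k$ for infinitely many $k$.
\end{theorem}
\begin{proof}
Take a maximal Hardy field $M\supseteq H$ and a nonprincipal ultrafilter $\cU$ on $\N$.
If some $h\in M$ satisfies $h(t_k)=y_k$ for almost all $k$, take $y=h$.
Otherwise $(y_k)$ realizes the cut whose lower part consists of those $h\in M$ with $h(t_k)<y_k$ for almost all $k$.
Apply Proposition~\ref{prop:finite} or Proposition~\ref{prop:infinite}, according to the depth of this cut.
\end{proof}

\section{The structure \texorpdfstring{$\RE$}{R\_E}}\label{sec:omin}

In this section, we prove Theorems~\ref{thm:A} and~\ref{thm:B}.
``Definable'' means definable with parameters in $\RE$, the expansion of the real field by all non-oscillating sets.

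\subsection{O-minimality}

\begin{theorem}\label{thm:omin}
The definable sets are exactly the non-oscillating sets, and $\RE$ is o-minimal.
\end{theorem}
\begin{proof}
The non-oscillating sets are closed under Boolean operations, cartesian products, and permutations of coordinates.
They include the semialgebraic sets, since every Hardy field extends to one containing $\R$.
For the first claim, it remains to treat projections.

Let $X\subseteq\R^{n+1}$ be non-oscillating, and let $\pi X\subseteq\R^n$ be its projection onto the first $n$ coordinates.
Let $\gamma$ be a Hardy curve with $\gamma(t_k)\in\pi X$ for some sequence $t_k\to+\infty$.
Choose $y_k\in\R$ with $(\gamma(t_k),y_k)\in X$.
The coordinates of $\gamma$ generate a countable Hardy field, so Theorem~\ref{thm:interpolation} gives a Hardy curve $(\gamma,y)$ with $y(t_k)=y_k$ for infinitely many $k$.
This curve meets $X$ at arbitrarily large times, so it eventually stays in $X$.
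Hence $\gamma$ eventually stays in $\pi X$.

Now let $X\subseteq\R$ be non-oscillating.
The Hardy curves $\pm x$ show that the boundary of $X$ is bounded, and the Hardy curves $a\pm1/x$ show that it does not accumulate at any $a\in\R$.
So the boundary is finite, and $X$ is a finite union of points and intervals.
\end{proof}

\begin{theorem}\label{thm:act}
Let $M$ be a maximal Hardy field.
\begin{enumerate}
\item If $F\colon\R^n\to\R$ is definable and $\gamma\in M^n$, then the germ of $F\circ\gamma$ lies in $M$.
\item Interpret each definable $X\subseteq\R^n$ in $M$ as the set of $\gamma\in M^n$ that are eventually in $X$.
Then $M$ is an elementary extension of $\RE$.
\end{enumerate}
Moreover, if $\cR$ is an expansion of the real field whose definable functions satisfy \textup{(1)} for every $M$, then every set definable in $\cR$ is definable in $\RE$.
\end{theorem}
\begin{proof}
Let $M^*\supseteq M$ be the ring of all germs $F\circ\gamma$ as in (1), for all $n$.
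The zero set of $F$ is non-oscillating, so each nonzero element of $M^*$ is eventually nonzero, and $M^*$ is a field.
By $\cC^1$ cell decomposition~\cite[Chapter~7]{vdD98}, we can partition $\R^n$ into finitely many definable sets, on each of which $F$ agrees with a definable $\cC^1$ function on an open neighborhood.
The curve $\gamma$ eventually stays in one of these sets.
If $\widetilde F$ is the corresponding $\cC^1$ function, then eventually
\[
(F\circ\gamma)'=\nabla\widetilde F(\gamma)\cdot\gamma',
\]
and the right side lies in $M^*$.
So $M^*$ is a Hardy field, and $M^*=M$ by maximality.

For (2), we argue as in~\cite[Section~5]{DMM94}: by induction on formulas, a formula holds of $\gamma$ in $M$ if and only if it eventually holds of $\gamma(t)$ in $\RE$.
Negation is handled by Theorem~\ref{thm:omin}, and existential quantification by definable choice and (1).

For the last claim, apply the hypothesis to the characteristic function of a set definable in $\cR$.
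A germ in a Hardy field with values in $\{0,1\}$ is eventually constant, so the set is non-oscillating.
\end{proof}

\subsection{The Hardy field of \texorpdfstring{$\RE$}{R\_E}}
To define a germ from $\E$, we must follow its graph along all Hardy curves, including those that converge to a finite point of the graph.
The next two lemmas deal with these curves.

\begin{lemma}\label{lem:pinned}
Let $P,P_1,\ldots,P_n\in\R(x)\{Y\}$.
Suppose that the system
\[
P(y)=0,\qquad P_1(y)\prec1,\ \ldots,\ P_n(y)\prec1
\]
has a solution in $\T$ and that $f$ is its only solution in $\cC^{<\infty}$.
Then $f\in\E$.
\end{lemma}
\begin{proof}
By Fact~\ref{fact:ADH}, every maximal Hardy field contains a solution, and this solution must be $f$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $F$ be analytic near $b\in\R$, and suppose that
\[
S(F,\ldots,F^{(n-1)})\,F^{(n)}=T(F,\ldots,F^{(n-1)}),
\]
where $n\geq1$ and $S,T$ are real polynomials.
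Put $p_i\coloneqq F^{(i)}(b)$, and suppose that $S(p_0,\ldots,p_{n-1})\neq0$.
Then the germs $F(b\pm1/x)$ lie in $\E$.
\end{lemma}
\begin{proof}
Let $\eta\in\{\pm1\}$ and $\Delta\coloneqq-\eta x^2\,d/dx$, so that $\Delta$ is differentiation with respect to $\zeta\coloneqq b+\eta/x$.
Consider the system
\[
S(y,\ldots,\Delta^{n-1}y)\,\Delta^ny=T(y,\ldots,\Delta^{n-1}y),\qquad\Delta^iy-p_i\prec1\quad(i<n).
\]
It is solved by the germ $F(b+\eta/x)$, and in $\T$ by the Taylor series of this germ in $\R[[x^{-1}]]$.
Let $y\in\cC^{<\infty}$ be any solution.
As a function of $\zeta$, the tuple $(y,\ldots,\Delta^{n-1}y)$ solves a first-order system on one side of $b$ and tends to $(p_0,\ldots,p_{n-1})$ as $\zeta\to b$.
The vector field of that system is analytic near this point.
So the tuple extends to a solution at $\zeta=b$, and uniqueness for the initial value problem gives $y=F(b+\eta/x)$.
Now apply Lemma~\ref{lem:pinned}.
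\end{proof}

\begin{theorem}\label{thm:E}
$H(\RE)=\E$.
\end{theorem}
\begin{proof}
Theorem~\ref{thm:act}(1) with $\gamma=x$ gives $H(\RE)\subseteq\E$.

Conversely, let $f\in\E$.
By Fact~\ref{fact:dalg}, there is a nonzero $P\in\R\{Y\}$ with $P(f)=0$.
Take $P$ of least order $r$ and, subject to this, of least degree in $Y^{(r)}$.
Put $S\coloneqq\partial P/\partial Y^{(r)}$.
Then $S(f)\neq0$, and differentiating $P(f)=0$ gives $S(f)f^{(r+1)}=T(f)$ for some $T\in\R\{Y\}$ of order at most $r$.
Choose $a\in\R$ and a $\cC^{r+1}$ representative of $f$ on $(a-1,+\infty)$ that satisfies this equation and for which $S(f)$ has no zero.
This representative is analytic, and Lemma~\ref{lem:local} applies to it at every $b\geq a$.

We claim that the graph $X$ of $f|_{(a,+\infty)}$ is non-oscillating.
Let $(h,g)$ be a Hardy curve, with coordinates in a maximal Hardy field $M$.
If $h\leq a$, then the curve eventually avoids $X$, so assume that $h>a$.
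It suffices to show that $f\circ h\in M$, since $g-f\circ h$ is then eventually zero or eventually nonzero.
If $h\to+\infty$, this is Lemma~\ref{lem:compose}, and if $h$ is constant, it is clear.
Otherwise $h=b\pm1/h_1$ for some real $b\geq a$ and some $h_1\in M^{>\R}$.
Then
\[
f\circ h=f(b\pm1/x)\circ h_1\in M
\]
by Lemmas~\ref{lem:local} and~\ref{lem:compose}.
\end{proof}

\begin{corollary}\label{cor:inverse}
If $f\in\E$ tends to $+\infty$, then its compositional inverse lies in $\E$.
Thus $\E^{>\R}$ is a group under composition.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:E}, the germ $f$ has a definable representative that is continuous and strictly increasing on a half-line.
Its inverse is definable, so the germ of the inverse lies in $H(\RE)=\E$.
Closure under composition follows in the same way.
\end{proof}

\subsection{Rolle leaves}
Let $U\subseteq\R^n$ be open, and let $\omega=a_1\,dx_1+\cdots+a_n\,dx_n$ be a nowhere vanishing $\cC^1$ form on $U$.
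Following~\cite{Spe99}, a \textbf{Rolle leaf} of $\omega$ is a connected embedded $\cC^1$ integral hypersurface $L$ of $\omega=0$ that is closed in $U$ and has the following property: every $\cC^1$ path in $U$ with both endpoints in $L$ is tangent to $\omega=0$ somewhere.

\begin{corollary}\label{cor:rolle}
If $U$ and $a_1,\ldots,a_n$ are definable, then so is every Rolle leaf $L$ of $\omega$.
In particular, every set definable in the Pfaffian closure of the real field is definable in $\RE$.
\end{corollary}
\begin{proof}
Let $\gamma$ be a Hardy curve that meets $L$ at arbitrarily large times.
Then $\gamma$ eventually stays in $U$.
By Theorem~\ref{thm:act}, the germ $\sum_ia_i(\gamma)\gamma_i'$ is hardian.
By the Rolle property it has arbitrarily large zeros, so it vanishes on a half-line $J$, which we take so that $\gamma$ is $\cC^1$ on $J$ and $\gamma(J)\subseteq U$.

The set of $t\in J$ with $\gamma(t)\in L$ is nonempty and closed in $J$.
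To see that it is open, take such a $t$ and suppose, say, that $a_n(\gamma(t))\neq0$.
Near $\gamma(t)$, the leaf is a graph $x_n=G(x_1,\ldots,x_{n-1})$.
Both $\gamma_n$ and $G(\gamma_1,\ldots,\gamma_{n-1})$ solve
\[
z'=-\sum_{i<n}(a_i/a_n)(\gamma_1,\ldots,\gamma_{n-1},z)\,\gamma_i'
\]
near $t$, and they agree at $t$, so they agree near $t$.
Hence $\gamma(J)\subseteq L$, and $L$ is non-oscillating.
\end{proof}

\end{document}
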